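# The Green–Griffiths–Lang conjecture for Büchi's surface of seven squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Büchi's surface $X_7$, an intersection of five quadrics in $\mathbf P^7$, is Kobayashi hyperbolic modulo finitely many curves. In particular it has finitely many rational and elliptic curves, and they contain every entire curve. Vojta proved the last assertion for $X_n$ with $n\ge 8$. Our proof also applies to certain intersections of three cubics in $\mathbf P^5$ and of two quintics in $\mathbf P^4$. It deforms a metric of non-positive curvature into one of strictly negative curvature, with the help of Ratner's theorem.

## Introduction

All varieties are defined over $\mathbf C$ unless stated otherwise. A sequence $x_1,\dots,x_n$ in a commutative ring is a *Büchi sequence* if the second differences of the squares $x_i^2$ are all equal to $2$. It is *trivial* if $x_i^2=(x+i)^2$ for some $x$. Büchi asked whether all long integer sequences of this kind are trivial. A positive answer would make the solvability of systems of diagonal quadratic equations undecidable; see the survey [PPV].

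Büchi sequences of length $n$ are the points with $x_0=1$ of the smooth surface
$$X_n=\{x_i^2-2x_{i+1}^2+x_{i+2}^2=2x_0^2,\ \ 1\le i\le n-2\}\subset \mathbf P^n .$$
The trivial ones lie on $2^n$ lines. For $n\ge6$ this surface is of general type, so the following conjectures of Green, Griffiths and Lang [GG, La] apply to it.

**Conjecture A.** *A surface of general type contains only finitely many curves of geometric genus $0$ or $1$.*

**Conjecture B.** *A surface $X$ of general type contains a proper algebraic subset which contains the image of every non-constant holomorphic map $\mathbf C\to X$.*

**Conjecture C.** *A surface of general type is Kobayashi hyperbolic modulo a proper algebraic subset $E$. That is, two distinct points have positive Kobayashi distance unless both lie in $E$.*

Conjecture C implies B, and B implies A. Conjectures A and B hold when $c_1^2>c_2$, by Bogomolov [Bo] and McQuillan [Mc]. However, $X_7$ has $c_1^2=128$ and $c_2=256$.

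Vojta [Vo] proved Conjectures A and B for $X_n$ when $n\ge 8$, using a symmetric differential that vanishes on an ample divisor. Garcia-Fritz [GF] extended his method to $k$-th powers. For $n=7$ Vojta's differential is still regular, but the ample twist is gone, so it need not vanish on elliptic or entire curves. To our knowledge the cases $n=6,7$ have remained open. We settle the case $n=7$.

We treat a slightly larger class of surfaces. Let $N(k-1)=4k$ with $k\ge2$, so that
$$(k,N)=(2,8),\ (3,6)\ \text{ or }\ (5,5).$$
Let $a_1,\dots,a_N\in\mathbf C^2$ represent distinct points of $\mathbf P^1$, and put
$$X=\{[x_1:\dots:x_N]\ :\ x_i^k=q(a_i)\ \text{for all $i$, for some binary quadratic form } q\}.$$
This is a smooth complete intersection of $N-3$ hypersurfaces of degree $k$. Taking $k=2$ and the points $\infty,1,\dots,7$ gives $X_7$.

**Theorem 1.** *For every $X$ as above there are a finite union of curves $E\subset X$ and a constant $c$ with the following properties.*

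(1) *$X$ is Kobayashi hyperbolic modulo $E$.*

(2) *If $f:C\to X$ is a non-constant morphism from a smooth projective curve and $f(C)\not\subset E$, then $\deg f^*\mathcal O(1)\le c\,(\operatorname{genus}(C)-1)$.*

*In particular, Conjectures A, B and C hold for $X$.*

To describe the curves of small genus, let $\mathbf D$ be the unit disc and $G=\operatorname{Aut}\mathbf D$. Let $\Gamma\subset G$ be the cocompact Fuchsian group such that $\mathbf D\to\Gamma\backslash\mathbf D=\mathbf P^1$ is branched exactly over the $a_i$, with index $k$. We call the points of $\mathbf D$ over the $a_i$ *vertices*. A *half-turn* is a rotation by $\pi$.

**Theorem 2.** (1) *If $k=2$, the rational curves on $X$ are the $128$ lines on which $q$ is a square. If $k=3$ or $5$, there is no rational curve on $X$.*

(2) *$X$ contains a curve of geometric genus $1$ if and only if there is $g\in G\setminus\Gamma$ such that every elliptic element of $\Gamma g$ is a half-turn about a point which is not a vertex. Such a $g$ commensurates $\Gamma$.*

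(3) *For very general $a_i$ there is no such curve. If moreover $k=3$ or $5$, then $X$ is Kobayashi hyperbolic.*

The application to Büchi's problem is as follows.

**Theorem 3.** (1) *The surface $X_7$ contains only finitely many curves $C_1,\dots,C_r$ $(r\ge0)$ of geometric genus $1$. Every non-constant Büchi sequence of seven meromorphic functions on $\mathbf C$ is trivial or lies on some $C_j$.*

(2) *Let $K$ be a number field and $S$ a finite set of places. Suppose that $X_7(K)$ is not Zariski dense, as the Bombieri–Lang conjecture predicts. Then there are only finitely many non-trivial Büchi sequences of length $7$ in the $S$-integers of $K$.*

**Remark 4.** (1) Curves of genus $1$ do occur. If $k=2$ and an involution of $\mathbf P^1$ permutes the $a_i$ without fixing any of them, then its lifts to $\mathbf D$ satisfy the condition in Theorem 2 (2). For eight consecutive integers this accounts for Allison's symmetric quadratic polynomials with eight consecutive square values [Al].

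(2) The proof does not compute $E$ or $c$, and we do not know whether $r=0$ in Theorem 3. It says nothing about $X_6$.

(3) The metric $h_0$ of §1 is a Hermitian version of Vojta's differential. The use of negatively curved singular metrics is the classical method of Ahlfors and Grauert, for which we follow [De]. Ratner's theorems were applied to geodesic curves on quotients of the bidisc by Möller and Toledo [MT], in their work on bounded negativity.

After the preparations in §1 and §2, we prove Theorem 1 in §3 and Theorems 2 and 3 in §4.

## §1. A metric of non-positive curvature

**1.1.** Let $\mathbf P^2$ be the plane of binary quadratic forms. No three of the lines $q(a_i)=0$ are concurrent. The map $\rho:X\to\mathbf P^2$, $x\mapsto q$, is a Galois cover with group $\mu_k^N/\mu_k$, and its ramification divisor is $(k-1)\sum_i\{x_i=0\}$.

Lift $\mathbf D\to\mathbf P^1$ to a holomorphic map $\alpha:\mathbf D\to\mathbf C^2\setminus\{0\}$. All zeros of $a_i\wedge\alpha$ have order $k$, so $a_i\wedge \alpha=y_i^k$ with $y_i$ holomorphic. The functions $\alpha\wedge\alpha'$ and $\prod y_i^{k-1}$ have the same divisor.

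If $\alpha$ is multiplied by a nowhere vanishing holomorphic function $v$, the modulus of the first function is multiplied by $|v|^2$. That of the second is multiplied by $|v|^{N(k-1)/k}=|v|^4$. Hence we may normalize $\alpha$ by
$$|\alpha\wedge\alpha'|=\prod_i|a_i\wedge\alpha|^{1-1/k},\tag{1}$$
and this determines $\alpha$ up to a constant of modulus $1$.

Put $\lambda(z)=4/(1-|z|^2)^2$, so that $\Delta\log\lambda=2\lambda$, where $\Delta=4\partial_z\partial_{\bar z}$. Define
$$\Pi:\mathbf D^2\to X,\quad \Pi(z,w)=[y_1(z)y_1(w):\dots:y_N(z)y_N(w)],$$
$$\sigma(z,w)=\frac{|\alpha(z)\wedge\alpha(w)|^2}{\sqrt{\lambda(z)\lambda(w)}} .$$
The zero set $M$ of $\sigma$ is the union of the graphs of the elements of $\Gamma$.

Let $\Lambda$ be the group generated by $\Gamma\times\Gamma$ and the exchange of the two factors. It acts properly and cocompactly on $\mathbf D^2$, and $\rho\circ\Pi:\mathbf D^2\to\operatorname{Sym}^2\mathbf P^1=\mathbf P^2$ is the quotient map. The word *invariant* will mean $\Lambda$-invariant.

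We use two Hermitian forms on $T\mathbf D^2$. The first is
$$p=p_1+p_2=\lambda(z)|dz|^2+\lambda(w)|dw|^2.$$
The second, denoted by $s$, is the pull back by $\Pi$ of the Fubini–Study metric. We also write $s$ for that metric on $X$.

**Lemma 1.2.** (1) *$\Pi$ is surjective, and $s$ and $\sigma$ are invariant.*

(2) *The Jacobian of $\Pi$ has the same divisor as $\alpha(z)\wedge\alpha(w)$. If $z$ is not a vertex and $\gamma\in\Gamma$, the kernel of $d\Pi$ at $(z,\gamma z)$ is spanned by $(1,-\gamma'(z))$.*

(3) *There is a constant $c_0>0$ such that $c_0^{-1}\sigma p\le s\le c_0\,p$.*

*Proof.* (1) An element of $\Gamma$ multiplies each $y_i/y_j$ by a $k$-th root of unity. So $\Pi$ is equivariant for a homomorphism $\Lambda\to\mu_k^N/\mu_k$, and $s$ is invariant.

A generator of the stabilizer of a vertex over $a_i$ fixes $y_j/y_l$ for $j,l\ne i$, and multiplies the local coordinate $y_i/y_l$ by a primitive $k$-th root of unity. Hence the homomorphism is onto. Since $\rho\circ\Pi$ is onto, so is $\Pi$.

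For $\gamma\in\Gamma$, the lift $(\gamma')^{1/2}\,\alpha\circ\gamma$ also satisfies (1). So it differs from $\alpha$ by a constant of modulus $1$. Together with $\lambda(\gamma z)|\gamma'(z)|^2=\lambda(z)$, this gives the invariance of $\sigma$.

(2) The Jacobian of $\rho\circ\Pi$ has the divisor of
$$(\alpha(z)\wedge\alpha(w))\prod_i \bigl(y_i(z)y_i(w)\bigr)^{k-1}.$$
The product over $i$ defines the pull back of the ramification divisor of $\rho$, which proves the first assertion. If $z$ is not a vertex, then $\rho$ is unramified at $\Pi(z,\gamma z)$. So near $(z,\gamma z)$ the map $\Pi$ is the quotient by the reflection $(z,w)\mapsto(\gamma^{-1}w,\gamma z)$.

(3) By cocompactness the two eigenvalues of $s$ with respect to $p$ are bounded above. By (2) their product is $\sigma$ times a positive continuous invariant function. ∎

Thus $\Pi$ is a local biholomorphism over $X\setminus\Pi(M)$. Two local sections of $\Pi$ over a connected open subset of $X\setminus\Pi(M)$ differ by an element of $\Lambda$. So every invariant function on $T\mathbf D^2$ descends to the tangent bundle of $X\setminus\Pi(M)$. This applies in particular to
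$$h_0=\sigma p .$$

**1.3.** Let $P=\mathbf D^2\times\mathbf P^1$ be the space of tangent lines to $\mathbf D^2$, with fibre coordinate $\tau=dw/dz$. The group $\Lambda$ acts on $P$ properly and cocompactly.

Let $V\subset TP$ be the rank $2$ bundle of vectors whose projection to $\mathbf D^2$ lies in the given line. A holomorphic immersion $F$ of a disc into $\mathbf D^2$ has a lift $\hat F=(F,[F'])$ to $P$, which is tangent to $V$. Every vector of $V$ with non-zero projection is a value of $\hat F'$ for some $F$.

We regard $p$ as a semi-positive Hermitian form on $V$. For a smooth real function $\psi$ on an open subset of $P$, let $L\psi$ be its Levi form restricted to $V$, normalized by
$$\Delta(\psi\circ\hat F)=L\psi(\hat F').$$
Let $v$ be a local nowhere vanishing holomorphic section of the tautological line bundle on $P$, and put
$$\kappa=L\bigl(\log p(v)-\tfrac12\log(\lambda(z)\lambda(w))\bigr).$$
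This is a smooth Hermitian form on $V$, independent of $v$. It is preserved by $G\times G$ and by the exchange of the factors. Since $\log|\alpha(z)\wedge\alpha(w)|$ is pluriharmonic outside $M$, we have
$$\Delta\log h_0(F')=\kappa(\hat F')\qquad\text{outside }F^{-1}(M).\tag{2}$$

For $g\in G$ we call
$$\mathcal L_g=\{(z,gz,g'(z)):z\in\mathbf D\}\subset P$$
a *leaf*. The leaves are disjoint. Their union is the closed real hypersurface $\mathcal L=\{p_1=p_2\}\cong G\times\mathbf D$. An element $(\gamma_1,\gamma_2)$ sends $\mathcal L_g$ to $\mathcal L_{\gamma_2g\gamma_1^{-1}}$, and the exchange of the factors sends it to $\mathcal L_{g^{-1}}$.

**Lemma 1.4.** (1) *The form $\kappa$ is semi-positive, and its null vectors are exactly the vectors tangent to leaves. In particular, $p+\kappa$ is positive definite on $V$.*

(2) *Let $K\subset P$ be closed and invariant, and let $Q$ be a continuous invariant Hermitian form on $V$, defined near $K$. Suppose that $Q$ is positive on the non-zero vectors tangent to leaves at points of $K$. Then there are $a,b>0$ such that $Q\ge ap-b\kappa$ on an invariant neighbourhood of $K$.*

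*Proof.* (1) Where $\tau\ne0,\infty$, put $u=\frac12\log(p_1/p_2)$, so that $p=2\sqrt{p_1p_2}\cosh u$. Along an immersed disc we have $\Delta\log p_i=2p_i$, and hence $\Delta u=p_1-p_2$. Therefore
$$\kappa=L(\log\cosh u)=p\tanh^2u+\frac{4|\partial u|^2}{\cosh^2u}.\tag{3}$$
The form $p$ vanishes only in the fibre direction, and $\partial u\neq0$ in that direction. So $\kappa$ is definite where $u\ne0$, and has a one-dimensional kernel where $u=0$. This kernel contains the tangent line to the leaf.

At $\tau=0$ a direct computation gives $\kappa=\lambda(z)|dz|^2+4\lambda(w)\lambda(z)^{-1}|d\tau|^2$, which is definite on $V$. The case $\tau=\infty$ is symmetric.

(2) By (1) and the compactness of $\Lambda\backslash K$, the form $Q+b\kappa$ is positive definite over $K$ for large $b$. The assertion follows by continuity. ∎

## §2. The exceptional leaves

**Definition 2.1.** Let $R\subset G$ be the set of non-trivial rotations which are not half-turns and whose fixed point is not a vertex. Put
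$$\mathcal E=G\setminus\Gamma R,\qquad \hat E=\bigcup_{g\in\mathcal E}\mathcal L_g,\qquad E=\bigcup_{g\in\mathcal E}\Pi(\text{graph of } g).$$
The set $R$ is open and non-empty, and it is stable under inversion and under conjugation by $\Gamma$. So $\mathcal E$ is a proper closed subset of $G$, stable under inversion, with $\Gamma\mathcal E\Gamma=\mathcal E$. It contains $\Gamma$, because the elliptic elements of $\Gamma$ fix vertices. Hence $\Pi(M)\subset E$.

**2.2.** The orbits of the diagonal subgroup $G_\Delta\subset G\times G$ on the compact space $(\Gamma\backslash G)^2$ correspond to the double cosets $\Gamma g\Gamma$. We use the following two results.

(a) *Each orbit is dense or compact, and it is compact exactly when $g$ commensurates $\Gamma$.* This is Ratner's orbit closure theorem [Ra], since $G_\Delta$ is a maximal subgroup of $G\times G$.

(b) *Suppose that the invariant probability measures on a sequence of compact orbits $O_n$ converge to $\mu$. Then $\mu$ is homogeneous, and there are $t_n\to1$ in $G\times G$ with $O_n\subset(\operatorname{supp}\mu)\,t_n$ for large $n$.* This is a case of the theorem of Mozes and Shah [MS].

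It follows that the union of infinitely many distinct compact orbits is dense. Indeed, a limit measure $\mu$ is $G_\Delta$-invariant, so it is either the Haar measure or is carried by one compact orbit $O$. In the second case $O_n=Ot_n$ for large $n$. Then $t_n$ normalizes $G_\Delta$ and hence lies in it. So $O_n=O$, a contradiction.

**Lemma 2.3.** (1) *$\mathcal E$ is a finite union of double cosets of elements commensurating $\Gamma$. Hence $\hat E$ is a closed invariant submanifold of $P$, and $E$ is a finite union of algebraic curves.*

(2) *If $g\notin\mathcal E$, there is a point of $\mathcal L_g$ at which $\sigma=0$ and $s/p>0$.*

*Proof.* (1) The first assertion follows from 2.2, since $\mathcal E$ is closed and proper. Each of these double cosets is a finite union of cosets of $\Gamma$, so $\mathcal E$ is discrete.

For $g\in\mathcal E$, the map $z\mapsto\Pi(z,gz)$ factors through the compact quotient of $\mathbf D$ by a subgroup of finite index in $\Gamma\cap g^{-1}\Gamma g$. So its image is an algebraic curve. The curves coming from one double coset are translates of each other under $\mu_k^N/\mu_k$.

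(2) Write $g=\gamma r$ with $\gamma\in\Gamma$ and $r\in R$, and let $z$ be the fixed point of $r$. Then $gz=\gamma z$ and $g'(z)\ne-\gamma'(z)$. Now apply Lemma 1.2 (2). ∎

By a *weight* we mean an invariant function $\varphi:P\to[-\infty,0]$ which is finite and smooth outside $\hat E$, and such that $e^\varphi$ is continuous and vanishes on $\hat E$.

**Lemma 2.4.** *There are a weight $\varphi_0$, an invariant open set $U\supset\hat E$ and a constant $b$ such that $L\varphi_0\ge p-b\kappa$ on $U\setminus\hat E$.*

*Proof.* We first work near the leaf $\mathcal L_1$. Put
$$Z=\frac{w-z}{1-\bar zw},\qquad Y=\tau\,\frac{(1-|z|^2)^2}{(1-\bar zw)^2}-1,\qquad m=\log(|Z|^2+|Y|^4).$$
The functions $|Z|$ and $Y$ are preserved by $G_\Delta$, and $\mathcal L_1=\{Z=Y=0\}$.

**Claim 2.4.1.** $Lm\ge\frac12p-288\kappa$ wherever $m$ is finite and sufficiently negative.

By $G_\Delta$-invariance and continuity, it suffices to check this along a curve $w=w(z)$ at $z=0$, with $Z,Y\ne0$ there. Write $w_1=w'(0)=1+Y$ and $w_2=w''(0)$, and let $\partial,\bar\partial$ denote derivatives in $z$ along the curve. At $z=0$ we have $Z=w(0)$ and
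$$\partial Y=w_2,\qquad \bar\partial Y=2w_1Z,\qquad \partial\bar\partial Y=2w_1Y+2Zw_2 .$$
It follows that
$$\partial\bar\partial\log|Z|^2=2\operatorname{Re}w_1,\qquad \partial\bar\partial\log|Y|^4=8\operatorname{Re}\bigl(w_1-Zw_2/Y^2\bigr).$$
By convexity, $\partial\bar\partial m$ is at least the mean of these two numbers, weighted by $|Z|^2$ and $|Y|^4$. Since $2|Z||Y|^2\le|Z|^2+|Y|^4$ and $\operatorname{Re}w_1>0$, we obtain
$$\Delta m\ge 8\operatorname{Re}w_1-16|w_2| .$$

The function $u$ in (3) satisfies
$$\partial u=-\frac{\bar Zw_1}{1-|Z|^2}-\frac{w_2}{2w_1}.$$
When $Z$ and $Y$ are small enough we therefore have
$$\operatorname{Re}w_1\ge\tfrac78,\qquad |w_2|\le3|\partial u|+\tfrac1{16},\qquad \kappa\ge2|\partial u|^2,\qquad p\le10 .$$
Hence $\Delta m\ge6-48|\partial u|\ge5-576|\partial u|^2\ge\frac12p-288\kappa$. This proves the claim.

For $g\in\mathcal E$, let $m_g$ be the transport of $m$ by $(1,g)$. The group $\Gamma\times\Gamma$ permutes these functions. By Lemma 2.3 (1) and cocompactness, for sufficiently negative $t_0$ the sets $\{m_g\le t_0\}$ are disjoint and form a locally finite family.

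Choose a smooth non-decreasing function $\chi\le0$ with $\chi(t)=t$ for $t\ll0$ and $\chi(t)=0$ for $t\ge t_0$. Consider the function which equals $\chi(m_g)$ on $\{m_g\le t_0\}$ and $0$ elsewhere. Adding to it its transform under the exchange of the factors gives $\varphi_0$. ∎

**Proposition 2.5.** *Let $\Omega\subset P$ be an invariant open set which meets $\mathcal L_g$ for every $g\notin\mathcal E$. Then there are a weight $\varphi$, an invariant open set $O\supset P\setminus\Omega$ and a constant $b>0$ such that*
$$L\varphi\ge p-b\kappa\ \text{ on } O\setminus\hat E,\qquad L\varphi\ge-b(p+\kappa)\ \text{ on }P\setminus\hat E .$$

*Proof.* Let $\varphi_0$ and $U$ be as in Lemma 2.4. Identify $\mathcal L$ with $G\times\mathbf D$, and let $x=(g_0,z_0)$ be a point of $\mathcal L\setminus(\Omega\cup U)$. Then $g_0\notin\mathcal E$. So there are a neighbourhood $W$ of $g_0$ in $G\setminus\mathcal E$ and an open hyperbolic disc $B\subset\mathbf D$ with $W\times B\subset\Omega$.

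Let $r$ be the distance from the centre of $B$, let $r_0$ be the radius of $B$, and choose $r_1>r(z_0)$. Take a smooth function $\beta$ on $\mathbf D$ with
$$\beta=\exp\bigl(-A/(r_1-r)\bigr)\ \text{ for } r_0\le r<r_1,\qquad \beta=0\ \text{ for } r\ge r_1.$$
On $r_0\le r<r_1$ its hyperbolic Laplacian is
$$\frac{A\beta}{(r_1-r)^4}\bigl(A-2(r_1-r)-(r_1-r)^2\coth r\bigr),$$
which is positive if the constant $A$ is large.

Multiply $\beta$ by a non-negative smooth function of $g$ which has compact support in $W$ and is positive at $g_0$. Extend the product from $\mathcal L$ to a smooth function on $P$ whose support is compact and disjoint from $\hat E$. Then sum over its $\Lambda$-translates. The Laplacian of the sum along the leaves is non-negative on $\mathcal L\setminus\Omega$ and positive at $x$.

By cocompactness, a finite sum $\psi$ of such functions has positive Laplacian along the leaves on all of $\mathcal L\setminus(\Omega\cup U)$. It vanishes on an invariant open set $U'$ with $\hat E\subset U'\subset U$.

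For large $A'$, the form $L(\varphi_0+A'\psi)$ is positive on the vectors tangent to leaves at all points of $K=P\setminus(\Omega\cup U')$. At points of $U$ this follows from Lemma 2.4, and at the other points it follows from the choice of $\psi$. Lemma 1.4 (2) now gives
$$L(\varphi_0+A'\psi)\ge ap-b\kappa$$
near $K$. We may take $a\le1$ and $b$ large, and then the same inequality holds on $U'\setminus\hat E$.

Divide $\varphi_0+A'\psi$ by $a$ and subtract a constant to make it non-positive. This gives a weight $\varphi$ satisfying the first inequality. The second follows after enlarging $b$, because $p+\kappa$ is definite and $\Lambda\backslash(P\setminus U')$ is compact. ∎

## §3. The proof of Theorem 1

We modify $h_0$ in two steps. The first makes its curvature negative near the points given by Lemma 2.3 (2). The second spreads this negativity along the leaves.

The holomorphic sectional curvature of the Fubini–Study metric is bounded above. So by Lemma 1.2 (3) there is a constant $c_1>0$ such that
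$$\Delta\log s(F')\ge-c_1\,p(F')$$
for every immersed disc $F$, wherever $s(F')\neq0$.

Apply Proposition 2.5 to $\Omega_1=\{\sigma>0\}$, which meets $\mathcal L_g$ for every $g\notin\Gamma$. We obtain a weight $\varphi_1$. By cocompactness the corresponding set $O$ contains $\{\sigma\le\sigma_0\}$ for some $\sigma_0>0$. Choose $\delta>0$ with $2\delta s\le\sigma_0p$, and put
$$h_1=\delta\,e^{(c_1+1)\varphi_1}s .$$
There is then a constant $b_1>0$ such that
$$\Delta\log h_1(F')\ge (p-b_1\kappa)(\hat F')\quad\text{where }\sigma\le\sigma_0\text{ and }h_1(F')\ne0.\tag{4}$$

The ratios $h_0/p$ and $h_1/p$ are continuous functions on $P$, so
$$\Omega_2=\{h_1>2h_0\}$$
is an invariant open subset of $P$. By Lemma 2.3 (2) it meets $\mathcal L_g$ for every $g\notin\mathcal E$. Proposition 2.5 applied to $\Omega_2$ gives a weight $\varphi_2$ and a constant $b_2$. Put
$$t=\frac1{2+b_1},\qquad \varepsilon=\frac t{1+b_2},\qquad h=e^{\varepsilon\varphi_2}\max\bigl(h_0,\ h_0^{1-t}h_1^t\bigr).$$

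The function $h$ on $T\mathbf D^2$ is continuous and invariant, and $h(\xi v)=|\xi|^2h(v)$ for $\xi\in\mathbf C$. It descends to the tangent bundle of $X\setminus E$, where it is positive on non-zero vectors. Since weights are non-positive, Lemma 1.2 (3) gives
$$h\le c_2\,s,\qquad c_2=\max(c_0,\delta).\tag{5}$$

**Claim 1.** Let $F$ be an immersed disc in $\mathbf D^2\setminus\Pi^{-1}(E)$. Then $\Delta\log h(F')\ge\varepsilon\,p(F')$ in the sense of distributions.

Both terms of the maximum are smooth and positive along $F$. Where $h_1<2h_0$, the lift $\hat F$ lies outside $\Omega_2$. So by (2),
$$\Delta\log(e^{\varepsilon\varphi_2}h_0)\ge\kappa+\varepsilon(p-b_2\kappa)\ge\varepsilon p .$$
Where $h_1>h_0/2$, we have $\sigma p<2\delta s\le\sigma_0p$, so (4) applies and
$$\begin{aligned}\Delta\log(e^{\varepsilon\varphi_2}h_0^{1-t}h_1^t)&\ge(1-t)\kappa+t(p-b_1\kappa)-\varepsilon b_2(p+\kappa)\\&=\varepsilon(p+\kappa)\ \ge\ \varepsilon p .\end{aligned}$$
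Thus each term satisfies the inequality near every point where it attains the maximum. The inequality is preserved by taking a maximum, which proves Claim 1.

**Claim 2.** Let $f:\mathbf D\to X$ be non-constant and holomorphic, with $f(\mathbf D)\not\subset E$. Then $\log h(f')$ extends to a subharmonic function on $\mathbf D$, and
$$\Delta\log h(f')\ \ge\ \frac{\varepsilon}{c_0}\,s(f')\ \ge\ \frac{\varepsilon}{c_0c_2}\,h(f').\tag{6}$$

Outside the discrete set $f^{-1}(E)\cup\{f'=0\}$, the map $f$ lifts locally to an immersed disc as in Claim 1. There (6) follows from Lemma 1.2 (3) and (5). By (5), the function $\log h(f')$ is locally bounded above on all of $\mathbf D$. So it extends subharmonically across the discrete set, and its Laplacian has non-negative mass on that set. This proves Claim 2.

The Ahlfors–Schwarz lemma [De, Lemma 3.2] says that if $\log\eta$ is subharmonic on $\mathbf D$ and $\Delta\log\eta\ge a\eta$ with $a>0$, then $\eta(0)\le 8/a$. Hence
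$$h(f'(0))\le 8c_0c_2/\varepsilon$$
for every holomorphic $f:\mathbf D\to X$ with $f(0)\notin E$.

So over $X\setminus E$ the Kobayashi–Royden metric of $X$ is bounded below by a constant multiple of $\sqrt h$, which is continuous and positive there. The Kobayashi distance is obtained by integrating that metric [Ro]. This proves (1).

Let $f:C\to X$ be as in (2). Then $h(f')$ is a singular metric on the tangent bundle of $C$, and the measure $\Delta\log h(f')$ has total mass $4\pi(2\operatorname{genus}(C)-2)$. The area of $C$ for $s(f')$ is a fixed multiple of $\deg f^*\mathcal O(1)$. Integrating the first inequality in (6) proves (2). ∎

## §4. The proofs of Theorems 2 and 3

**4.1.** We prove Theorem 2. The curve $\Pi(M)$ is the inverse image of the conic of squares, and is given by $x_i^k=(a_i\wedge \xi)^2$ with $[\xi]\in\mathbf P^1$. If $k=2$, it consists of the $128$ lines $x_i=\pm\, a_i\wedge \xi$. If $k=3$ or $5$, the normalization of each component is a Galois cover of $\mathbf P^1$ with ramification index $k$ over every $a_i$. So it has genus at least $2$.

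Now let $f:C\to X$ be the normalization of an irreducible curve not contained in $\Pi(M)$. By (2), Lemma 1.4 (1) and Lemma 1.2 (3), the argument of Claim 2 shows that $\log h_0(f')$ is subharmonic in every local coordinate on $C$. The total mass of its Laplacian is $4\pi(2\operatorname{genus}(C)-2)$, so $C$ is not rational. This proves (1).

Suppose that $C$ has genus $1$. Then $\log h_0(f')$ is harmonic, so $h_0$ induces a smooth positive metric on $C$, and $\kappa$ vanishes along the local lifts of $f$. By Lemma 1.4 (1), such a lift lies in the graph of some $g\in G\setminus\Gamma$. By analytic continuation, $z\mapsto\Pi(z,gz)$ induces a holomorphic map $\pi:\mathbf D\to C$. The metric on $C$ pulls back to $2\sigma(z,gz)\lambda(z)|dz|^2$, and therefore
$$\operatorname{ord}_z\pi'=\operatorname{ord}_z\bigl(\alpha\wedge(\alpha\circ g)\bigr)\quad\text{for all } z\in\mathbf D.\tag{7}$$

We determine when (7) holds. Both sides are zero unless $z$ is the fixed point of an elliptic element $\gamma^{-1}g\in\Gamma g$. Let $z$ be such a point.

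- If $z$ is not a vertex, the right side is $1$. By Lemma 1.2 (2) and its proof, the left side is $1$ if $\gamma^{-1}g$ is a half-turn, and $0$ otherwise.
- If $z$ is a vertex over $a_i$, the right side is at least $k$. The left side is at most $1$, because the coordinate $x_i=y_i(z)y_i(gz)$ vanishes to order exactly $2$.

So (7) is equivalent to the condition on $g$ in Theorem 2 (2).

Conversely, let $g$ satisfy that condition. Then $g\in\mathcal E$. By Lemma 2.3, $g$ commensurates $\Gamma$ and the image of its graph is an algebraic curve, with normalization $C$ say. The map $\pi:\mathbf D\to C$ is surjective and satisfies (7). So $h_0$ induces a smooth positive metric on $C$, which is flat by (2). Hence $C$ has genus $1$. This proves (2).

Arithmetic Fuchsian groups form countably many conjugacy classes. The commensurator of a non-arithmetic lattice is discrete [Ma, Chapter IX]. By Singerman's classification [Si], a very general Fuchsian group of genus $0$ with $N\ge5$ periods lies in no larger Fuchsian group.

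So for very general $a_i$ the group $\Gamma$ is its own commensurator. Then $\mathcal E=\Gamma$, $E=\Pi(M)$, and there is no curve of genus $1$. If $k=3$ or $5$, all components of $E$ have genus at least $2$. By Theorem 1 the surface $X$ then contains no entire curve, so it is hyperbolic by Brody's theorem [Br]. This proves (3). ∎

**4.2.** We prove Theorem 3. By Theorem 1, every curve of genus at most $1$ on $X_7$ is a component of $E$. By Theorem 2 (1), the rational ones are the trivial lines.

A non-constant Büchi sequence of seven meromorphic functions defines a non-constant holomorphic map $\mathbf C\to X_7$. By Theorem 1 its image lies in a component of $E$, and by Picard's theorem this component has genus at most $1$. This proves (1).

Under the assumption in (2), the set $X_7(K)$ lies in a finite union of points and geometrically irreducible curves. Each of these curves is a trivial line or has positive genus. By Siegel's theorem, the affine part $x_0\neq0$ of a curve of positive genus has only finitely many $S$-integral points. This proves (2). ∎
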